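# Critical Sobolev bounds imply scattering for the non-radial defocusing NLS, with exponential spacetime bounds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a solution of $iu_t+\Delta u=|u|^pu$ on $\mathbb R^3$, $p>2$, that stays bounded in the critical Sobolev space is global and scatters. No symmetry is assumed. The proof also works in higher dimensions, and settles the energy-supercritical critical norm conjecture in dimensions three and four. It bounds the scattering norm by $\exp(E^C)$, where $E$ bounds the critical norm. This bound is new even for the non-radial energy-critical equation. We also obtain a logarithmic lower bound on the critical norm at a singularity.

## 1. Introduction

Consider
$$iu_t+\Delta u=F(u):=|u|^pu\qquad\text{on } I\times\mathbb R^d. \tag{1}$$
The scaling $u\mapsto\lambda^{2/p}u(\lambda^2t,\lambda x)$ preserves $\dot H^s$, where $s=\frac d2-\frac2p$. Put $a=\frac{2(d+2)}d$, $b=\frac{p(d+2)}2$, and
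$$S(J)=\|u\|_{L^b(J\times\mathbb R^d)},\qquad Z(J)=\big\||\nabla|^su\big\|_{L^\infty_tL^2_x\cap L^2_tL^{2d/(d-2)}_x(J\times\mathbb R^d)}.$$
A *solution* is a function $u\in C(I;\dot H^s)$ that obeys Duhamel's formula and has $Z(J)<\infty$ for compact $J\subset I$. This is the class given by the local theory [4, 11]. Blow-up means divergence of $S$.

The *critical norm conjecture* [11, Section 1] asserts that $S(I)$ is bounded in terms of $\sup_I\|u(t)\|_{\dot H^s}$. For $s>1$ some such hypothesis is necessary, since smooth solutions can blow up [16], even in dimensions three and four [2].

### Previous results

The tables in [13] summarize what is known for $s\ge\frac12$.

* For $d=3$, the conjecture holds for $s=\frac12$ (Kenig–Merle [10]), $\frac12<s\le\frac34$ (Murphy [18]) and $s=1$ (Colliander–Keel–Staffilani–Takaoka–Tao [6]). For $\frac34<s<1$, and in the whole supercritical range $1<s<\frac32$, it was known only for radial solutions (Murphy [19]).
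* For $d=4$, it holds for $\frac12\le s\le\frac32$ [7, 17, 18, 20]. For $\frac32<s<2$ it was known only for radial solutions (Lu–Zheng [14]).
* For $d\ge5$, it holds under smoothness restrictions on $F$ [9, 11, 12, 18, 25, 26].

The non-radial proofs use compactness, which gives no explicit bound, or induction on energy, which gives bounds of tower type or worse. For radial solutions, Tao [22] proved a bound $\exp(E^C)$ when $s=1$, and Bulut [3] proved a quantitative bound when $(d,p)=(3,6)$.

### New results

Throughout we assume
$$d\ge3,\qquad p>\max(1,6/d),\qquad p\text{ is an even integer or }\lceil s\rceil<p+1. \tag{2}$$
The last condition is automatic for $d\le6$. Note that (2) gives $s>\frac12$. For $d=3$ it says exactly that $\frac12<s<\frac32$.

**Theorem 1.** *Assume (2). There is $C=C(d,p)$ such that every solution with $\sup_I\|u(t)\|_{\dot H^s}\le E$, where $E\ge2$, satisfies*
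$$S(I)\le\exp(E^C).$$
*Consequently $e^{-it\Delta}u(t)$ converges in $\dot H^s$ at both ends of $I$. There is no blow-up at a finite endpoint, and $u$ scatters at an infinite one.*

This has three immediate consequences.

1. With the results above, the conjecture now holds for every $s\ge\frac12$ in dimensions three and four.
2. For $d=3,4,5$, every solution of the defocusing energy-critical equation with energy $\mathcal E$ has $S(\mathbb R)\le\exp((2+\mathcal E)^C)$. This extends Tao's radial bound to general data.
3. The scattering theorem outside a convex obstacle in [13], which assumes the three-dimensional conjecture for $s\ge\frac12$, becomes unconditional.

**Theorem 2.** *Assume (2) and $s>1$. Let $u$ be a solution on $[0,T_*)$ that blows up at $T_*<\infty$, with $u(0)\in\dot H^{s'}$ for some $s'>s$. Then there is $c=c(d,p)>0$ such that, for $t$ close to $T_*$,*
$$\sup_{0\le t'\le t}\|u(t')\|_{\dot H^s}\ge|\log(T_*-t)|^c .$$

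Merle and Raphaël [15] proved a logarithmic lower bound for radial focusing equations with $s<1$. We do not treat $0<s<\frac12$ or $d\le2$.

### Method

The starting point is an idea from Tao's study of the radial focusing cubic equation [21]. After subtracting the free wave coming from the past, or from the future, what remains is a pure Duhamel term. Its distant part is small by dispersion, one may use whichever time direction is favourable, and iteration shows that it cannot concentrate at high frequency. Proposition 6 is a scale-invariant, non-radial statement of this kind.

The new step is to apply the interaction Morawetz inequality of [5] to the high frequencies of $u$ *minus the free wave generated by their past*. If the nonlinearity has size $\varepsilon$ at one scale, this difference has $L^2$ norm about $\varepsilon$. The Morawetz inequality then makes the nonlinearity of size $\varepsilon^{1+c}$ at the next scale.

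The overall scheme, $\varepsilon$-regularity combined with backward propagation of smallness from a pigeonholed scale, is modelled on Navier–Stokes theory [8, 23]. The final subdivision according to two free waves follows Bourgain [1] and Tao [22].

## 2. Preliminaries

**Conventions.** Constants $C,c>0$ depend only on $d,p$. We write
$$X\lesssim Y\quad\text{to mean}\quad X\le E^CY.$$
We set $\varepsilon=E^{-C_0}$, where $C_0=C_0(d,p)$ is chosen last. The other constants do not depend on $C_0$ until the proofs of the two theorems. Thus a positive power of $\varepsilon$ absorbs any implicit constant.

Let $P_{\le N}$ have symbol $\varphi(\xi/N)$, where $\varphi$ is smooth and radial, $0\le\varphi\le1$, $\varphi=1$ on $|\xi|\le1$, and $\varphi=0$ on $|\xi|\ge2$. Put $P_{>N}=1-P_{\le N}$ and $P_N=P_{\le N}-P_{\le N/2}$. The letters $M,N$ denote powers of two.

The Strichartz estimates and the fractional chain rule [11, Section 2] give, for $t_0\in J$ and some $C_1=C_1(d,p)\ge1$,
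$$S(J)+\big\||\nabla|^su\big\|_{L^a_{t,x}}\le CZ(J),\qquad Z(J)\le C_1\|u(t_0)\|_{\dot H^s}+C_1S(J)^pZ(J). \tag{3}$$
The same estimates show that $S(I)<\infty$ implies the convergence claimed in Theorem 1. So it suffices to bound $S$ on compact intervals.

When $s<1$ we may also assume that $\nabla u$ is continuous in $L^2$ and has finite Strichartz norms. Indeed, since $s<1<p$, the fractional product and chain rules make the nonlinear estimate behind (3) locally Lipschitz. So on a compact interval $u$ is a limit, in the norm $Z$, of solutions with Schwartz data, and these retain their $H^1$ regularity.

**Exponents.** Define
$$\alpha=\tfrac2p,\quad\sigma=s-\tfrac12,\quad q=\tfrac{2d}{d-3},\quad q'=\tfrac{2d}{d+3},\quad r=(p+1)q',\quad\rho=\tfrac{2pd}3,\quad\theta=\min\big(p,\tfrac{pd}3-1\big).$$
For $d=3$ this gives $q=\infty$, $r=p+1$, $\rho=2p$ and $\theta=p-1$. By (2), we have $\sigma>0$, $\theta>1$ and $r>2$. Also
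$$\frac1{q'}=\frac12+\frac p\rho,\qquad\frac12=\frac1q+\frac p\rho,\qquad\frac d2-\frac dr=s-\frac{\sigma}{p+1}.$$
The dispersive and Bernstein inequalities give
$$\|e^{it\Delta}P_{\le\eta}\|_{L^{q'}\to L^q}\le C\min(\eta^3,|t|^{-3/2}). \tag{4}$$

We measure concentration at frequency $M$ by the scale-invariant quantity
$$A_M(f)=M^{s-3/2}\|P_Mf\|_q .$$
If $\|f\|_{\dot H^s}\lesssim1$, then $A_M(f)\lesssim1$ and
$$\|P_Mf\|_\infty\lesssim M^\alpha A_M(f),\qquad M^\sigma\|P_Mf\|_r^{p+1}+M^{-1/2}\|P_Mf\|_\rho^p\lesssim A_M(f)^\theta. \tag{5}$$
To see this, scale to $M=1$. For $m\ge q$, Bernstein's inequality gives $\|P_1f\|_m\lesssim A_1(f)$. For $2\le m\le q$, Hölder's inequality gives $\|P_1f\|_m\lesssim A_1(f)^{\kappa(m)}$, where $\kappa(m)=\frac{2d}3(\frac12-\frac1m)$. Finally, $(p+1)\kappa(r)=p\kappa(\rho)=\frac{pd}3-1$.

We measure the nonlinearity at frequencies above $N$ by
$$g_N(t)=\|P_{>N}u(t)\|_r^{p+1}+N^{-s}\|P_{\le N}u(t)\|_\rho^p .$$
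Summing (5) gives $g_N\lesssim N^{-\sigma}$.

From now on we write $\ell=P_{\le1}u$ and $h=P_{>1}u$. Then
$$(i\partial_t+\Delta)h=F(u)-F(\ell)+R_0,\qquad R_0=P_{>1}F(\ell)-P_{\le1}\big(F(u)-F(\ell)\big). \tag{6}$$

**Lemma 3.** *We have $\|P_{>1}F(u)\|_{q'}\lesssim g_1$ and $\|R_0\|_{H^1}\lesssim\|h\|_r^{p+1}+\|\ell\|_\infty^p\lesssim g_1$.*

*Proof.* We have $|F(u)-F(\ell)|\lesssim|h|^{p+1}+|\ell|^p|h|$. The first term has $L^{q'}$ norm $\|h\|_r^{p+1}$. Since $\|h\|_2\lesssim1$, the second has $L^{q'}$ norm $\lesssim\|\ell\|_\rho^p$ and $L^2$ norm $\lesssim\|\ell\|_\infty^p$.

Let $k=\lceil s\rceil$. By (2), $|\nabla^kF(\ell)|$ is bounded by a sum of terms $C|\ell|^{p+1-n}\prod_{i=1}^n|\nabla^{j_i}\ell|$, with $j_i\ge1$, $\sum j_i=k$ and $n\le p+1$. For $m=\rho$ and $m=\infty$, we use the Gagliardo–Nirenberg inequality
$$\|\nabla^j\ell\|_{m_j}\le C\|\ell\|_m^{1-j/k}\|\nabla^k\ell\|_2^{j/k},\qquad\frac1{m_j}=\frac{1-j/k}m+\frac{j}{2k}.$$
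Since $\|\nabla^k\ell\|_2\lesssim1$, Hölder's inequality gives
$$\|\nabla^kF(\ell)\|_{q'}\lesssim\|\ell\|_\rho^p,\qquad\|\nabla^kF(\ell)\|_2\lesssim\|\ell\|_\infty^p.$$
These bounds control $P_{>1}F(\ell)$ in $L^{q'}$ and in $H^1$. Finally, $P_{\le1}$ maps $L^{q'}+L^2$ to $H^1$, and $\|\ell\|_\infty\lesssim\|\ell\|_\rho$. ∎

## 3. The Morawetz inequality for a difference

Write $\{\mathcal N,v\}=\operatorname{Re}(\bar{\mathcal N}\nabla v-\bar v\nabla\mathcal N)$, and let $Q_-$ denote the negative part of $Q$. The next lemma is the forced interaction Morawetz inequality of [5, 6, 24], in the form we need.

**Lemma 4.** *Let $J$ be a compact interval. Suppose that $v\in C_tH^1\cap L^a_tW^{1,a}$ solves $(i\partial_t+\Delta)v=\mathcal N$ on $J$, where $\mathcal N\in L^{a'}_tW^{1,a'}+L^1_tH^1$. Put $\mathfrak m=2\operatorname{Im}(\bar v\mathcal N)$, and suppose that $\{\mathcal N,v\}=-\nabla Q+B$ with $Q,B\in L^1_{t,x}$. Let $V=\sup_J\|v\|_2$ and $\Pi=\sup_J\|v\|^2_{\dot H^{1/2}}$. Then $\frac d{dt}\|v\|_2^2=\int\mathfrak m\,dx$, and for every $M$,*
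$$M^{3-d}\int_J\|P_Mv\|_4^4\,dt\le C\,\Pi\big(V^2+\|\mathfrak m\|_{L^1_{t,x}}+\|Q_-\|_{L^1_{t,x}}\big)+CV^2\|B\|_{L^1_{t,x}} .$$

*Proof.* First let $v$ have bounded frequency support. With $\mathbf j=\operatorname{Im}(\bar v\nabla v)$,
$$\partial_t|v|^2=-2\operatorname{div}\mathbf j+\mathfrak m,\qquad\partial_t\mathbf j_k=\tfrac12\partial_k\Delta|v|^2-2\partial_l\operatorname{Re}(\partial_k\bar v\,\partial_lv)+\{\mathcal N,v\}_k .$$
Let $\psi(x)=|x|$ and $\omega=\nabla\psi*|v|^2$, and differentiate $\int\omega\cdot\mathbf j\,dx$ in time.

The terms containing the Hessian of $\psi$ add up to
$$2\iint\psi_{kl}(x-y)\Big[|v(y)|^2\operatorname{Re}(\partial_k\bar v\,\partial_lv)(x)-\mathbf j_k(x)\mathbf j_l(y)\Big]dx\,dy .$$
This is nonnegative, by convexity of $\psi$, symmetrization in $x,y$, and Cauchy–Schwarz. The term containing $-\Delta^2\psi$ equals $c\mathcal D$, where
$$\mathcal D=\int|v|^4\,dx\quad(d=3),\qquad\mathcal D=\iint\frac{|v(x)|^2|v(y)|^2}{|x-y|^3}\,dx\,dy\quad(d\ge4).$$

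By Hardy's inequality and interpolation, multiplication by $\nabla\psi$ is bounded on $\dot H^{1/2}$. Hence $\|\nabla\psi*\mathbf j\|_\infty\le C\Pi$, and
$$c\int_J\mathcal D\,dt\le C\Pi\big(V^2+\|\mathfrak m\|_{L^1_{t,x}}\big)-\int_J\!\int\omega\cdot\{\mathcal N,v\}\,dx\,dt .$$
For general $v$, apply this and the mass identity to $P_{\le N}v$ and let $N\to\infty$. Both $\mathfrak m$ and the bracket converge in $L^1_{t,x}$, and $\omega$ converges uniformly. So both statements persist.

Now $|\omega|\le V^2$, and Hardy's inequality gives $0\le\operatorname{div}\omega\le C\Pi$. Integrating by parts bounds the last term from above by $C\Pi\|Q_-\|_{L^1}+V^2\|B\|_{L^1}$.

Finally, let $K_M$ be the absolute value of the kernel of $P_M$. Then $|P_Mv|^2\le CK_M*|v|^2$ and $K_M*K_M(x)\le CM^{d-3}|x|^{-3}$. So $\|P_Mv\|_4^4\le CM^{d-3}\mathcal D$ for $d\ge4$. For $d=3$ this bound is immediate. ∎

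The defocusing sign is used only in the next lemma.

**Lemma 5.** *Let $G=F(w+v)-F(w)$. Then $\{G,v\}=-\nabla Q_0+B_0$, where $|Q_0|\le C(|v|+|w|)^p|v|^2$ and*
$$|\operatorname{Im}(\bar vG)|+(Q_0)_-\le C\big(|w||v|^{p+1}+|w|^p|v|^2\big),\qquad|B_0|\le C|\nabla w|\big(|v|^{p+1}+|w|^{p-1}|v|^2\big).$$

*Proof.* The identity $\operatorname{Im}(\bar vG)=(|w+v|^p-|w|^p)\operatorname{Im}(\bar vw)$ gives the bound on this term. Next put
$$H=\frac{|w+v|^{p+2}-|w|^{p+2}}{p+2}-\operatorname{Re}\big(\overline{F(w)}\,v\big),\qquad\Gamma=G-DF(w)v.$$
The real derivative $DF(w)$ is symmetric, so $\nabla H=\operatorname{Re}(\bar G\nabla v)+\operatorname{Re}(\bar\Gamma\nabla w)$. Since $\{G,v\}=2\operatorname{Re}(\bar G\nabla v)-\nabla\operatorname{Re}(\bar vG)$, we may take
$$Q_0=\operatorname{Re}(\bar vG)-2H,\qquad B_0=-2\operatorname{Re}(\bar\Gamma\nabla w).$$
As $p>1$, Taylor's theorem gives the bounds on $|Q_0|$ and $|B_0|$.

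The function $Q_0$ is continuous and homogeneous in $(v,w)$, and it equals $\frac p{p+2}|v|^{p+2}$ at $w=0$. So $Q_0\ge0$ when $|w|\le c|v|$. In the remaining region, $|Q_0|\le C|w|^p|v|^2$. ∎

## 4. Absence of high-frequency concentration

**Proposition 6.** *Let $u$ be a solution on $[T_-,0]$ with $\|u(t)\|_{\dot H^s}\le E$, and let $u^-(t)=e^{i(t-T_-)\Delta}u(T_-)$. Suppose that $0<T\le|T_-|$ and*
$$A_M(u^-(t))\le\varepsilon^3\qquad\text{for }-T\le t\le0,\quad M\ge T^{-1/2}. \tag{7}$$
*Then $A_M(u(0))\le\varepsilon^{1/2}$ for all $M\ge\exp(\varepsilon^{-C})\,T^{-1/2}$.*

We assume these hypotheses throughout this section. Put $D=\varepsilon^{-2p}$. Call $N$ **quiet** if $2DN^{-2}\le T$ and
$$N^{\sigma+2}\int_{t-N^{-2}}^tg_N(t')\,dt'\le\varepsilon\qquad\text{for all }t\in[-DN^{-2},0].$$
This notion and (7) are both compatible with dyadic rescaling. We will show that every sufficiently large $N$ is quiet.

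### 4.1. The free wave generated by the past

**Lemma 7.** *Suppose that $1$ is quiet. For $-D/2\le t_0\le t\le0$ and $1\le\eta\le\varepsilon^{-2}$,*
$$\big\|P_{\le\eta}e^{i(t-t_0)\Delta}h(t_0)\big\|_q\lesssim\varepsilon+\int_{t_0-1}^{t_0}\min\big(\eta^3,(t-t')^{-3/2}\big)g_1(t')\,dt'. \tag{8}$$
*Moreover, for any quiet $N$,*
$$A_{4N}(u(t))\lesssim\varepsilon\qquad\text{for }-\tfrac12DN^{-2}\le t\le0. \tag{9}$$

*Proof.* Duhamel's formula gives
$$e^{i(t-t_0)\Delta}h(t_0)=P_{>1}u^-(t)-i\int_{T_-}^{t_0}e^{i(t-t')\Delta}P_{>1}F(u(t'))\,dt'.$$
Apply $P_{\le\eta}$. By (7), the first term has $L^q$ norm
$$\lesssim\sum_{2\le M\le4\eta}\varepsilon^3M^{3/2-s}\lesssim\varepsilon^3\eta\le\varepsilon.$$

For the integral, use (4) and Lemma 3. The interval $[t_0-1,t_0]$ gives the integral in (8). For $1\le j\le D/2$, the interval $[t_0-j-1,t_0-j]$ contributes $\lesssim\varepsilon j^{-3/2}$, by quietness. Since $g_1\lesssim1$, all earlier times contribute $\lesssim D^{-1/2}\le\varepsilon$. This proves (8).

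For (9), scale to $N=1$, take $t=t_0$ and $\eta=8$, and use $P_4u=P_4P_{\le8}h$. ∎

### 4.2. The inductive step

**Lemma 8.** *If every $M\in[N/D,N]$ is quiet, then $2N$ is quiet.*

*Proof.* Scale to $N=1$ and fix $t_1\in[-D/4,0]$. It suffices to prove
$$\int_{t_1-1/4}^{t_1}g_2\,dt\lesssim\varepsilon^{1+c}. \tag{10}$$

**Step 1: low frequencies.** On $[-D/2,0]$, (9) gives $A_M(u)\lesssim\varepsilon$ for $4/D\le M\le4$. For smaller $M$ we use $A_M(u)\lesssim1$. Summing (5), we obtain on this interval
$$\|\ell\|_\infty\lesssim\varepsilon+D^{-\alpha}\lesssim\varepsilon,\qquad\|P_{\le2}u\|_\rho^p\lesssim\varepsilon^\theta+D^{-1/2}\lesssim\varepsilon^\theta. \tag{11}$$
Since $\theta>1$, this handles the second term of $g_2$.

**Step 2: subtracting a free wave.** We have $\int_{t_1-2}^{t_1}g_1\le2\varepsilon$. By the Hardy–Littlewood maximal inequality, there is $t_0\in[t_1-1,t_1-\frac12]$ such that
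$$\int_{[t_0-\tau,t_0+\tau]\cap[t_1-2,t_1]}g_1\,dt\le C\varepsilon\tau\qquad\text{for all }\tau>0. \tag{12}$$
On $J=[t_0,t_1]$ define
$$\eta=\varepsilon^{-1/s},\qquad z(t)=P_{\le\eta}e^{i(t-t_0)\Delta}h(t_0),\qquad v=h-z,\qquad w=\ell+z.$$
Then $u=v+w$ and $\|v\|_{\dot H^s}\lesssim1$. Also $\|v(t_0)\|_2\lesssim\eta^{-s}=\varepsilon$.

Use (8) and (12), decomposing dyadically in the distance to $t_0$. This gives
$$\|z(t)\|_q\lesssim\varepsilon(t-t_0)^{-1/2},\qquad\int_J\|z\|_q\,g_1\,dt\lesssim\varepsilon^2. \tag{13}$$
Since $\frac2{4p}+\frac d\rho=\frac d2-s$, the Strichartz and Sobolev inequalities give $\|z\|_{L^{4p}_tL^\rho_x}\lesssim1$. Also $(t-t_0)^{-1/2}\in L^{4/3}(J)$. Hence
$$\beta(t):=\|z\|_q\big(\|z\|_\rho+\|\ell\|_\rho\big)^p\qquad\text{satisfies}\qquad\int_J\beta\,dt\lesssim\varepsilon. \tag{14}$$

By (6),
$$(i\partial_t+\Delta)v=G+R,\qquad G=F(w+v)-F(w),\qquad R=R_0+F(\ell+z)-F(\ell).$$
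Put $\tilde\ell=|\ell|+|\nabla\ell|$ and $\tilde z=|z|+\eta^{-1}|\nabla z|$. By Bernstein's inequality, their Lebesgue norms are comparable to those of $\ell$ and $z$. Both $|R-R_0|$ and $\eta^{-1}|\nabla(R-R_0)|$ are $\lesssim(\tilde\ell+\tilde z)^p\tilde z$, which has $L^2$ norm $\lesssim\beta$. Lemma 3 and (14) therefore give
$$\int_J\big(\|R\|_2+\eta^{-1}\|\nabla R\|_2\big)dt\lesssim\varepsilon. \tag{15}$$

**Step 3: mass and Morawetz estimates.** We have $v\in C_tH^1\cap L^a_tW^{1,a}$ and $v,w,\nabla w\in L^b_{t,x}$. So $G\in L^{a'}_tW^{1,a'}$, by Hölder's inequality. We also have
$$\{R,v\}=\nabla\operatorname{Re}(\bar Rv)-2\operatorname{Re}(\bar v\nabla R).$$
Thus Lemma 4 applies with $Q=Q_0-\operatorname{Re}(\bar Rv)$ and $B=B_0-2\operatorname{Re}(\bar v\nabla R)$. Writing $W=\tilde\ell+\tilde z$, Lemma 5 gives
$$|\mathfrak m|+Q_-+\eta^{-1}|B|\lesssim e:=W|v|^{p+1}+W^p|v|^2+|v|\big(|R|+\eta^{-1}|\nabla R|\big).$$

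We bound the first two terms of $e$ in two regions.

* Where $|v|\le2\tilde z$, they are $\lesssim W^p\tilde z|v|$. The spatial integral of this is $\lesssim\beta\|v\|_2$.
* Where $|v|>2\tilde z$, we have $|v|\le2|h|$. Since $\tilde\ell\lesssim\varepsilon$ and $2\le p+1\le r$, they are $\lesssim\tilde z|h|^{p+1}+\varepsilon(|v|^2+|h|^r)$. As $\|h\|_r\lesssim1$, the spatial integral of this is $\lesssim\|z\|_qg_1+\varepsilon\|v\|_2^2+\varepsilon g_1$.

With $V=\sup_J\|v\|_2$, estimates (13)–(15) now give
$$\|e\|_{L^1_{t,x}}\lesssim\varepsilon^2+\varepsilon V+\varepsilon V^2 .$$
The mass identity gives $V^2\lesssim\varepsilon^2+\|e\|_{L^1_{t,x}}$. Absorbing the term $\varepsilon V^2$, we find
$$V\lesssim\varepsilon,\qquad\|e\|_{L^1_{t,x}}\lesssim\varepsilon^2.$$
Interpolation with $\dot H^s$ gives $\Pi\lesssim\varepsilon^{2-1/s}=\eta\varepsilon^2$. So Lemma 4 yields
$$\int_J\|P_Mv\|_4^4\,dt\lesssim M^{d-3}\eta\,\varepsilon^4=M^{d-3}\eta^{1-4s}. \tag{16}$$

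**Step 4: the gain for $v$.** For $M\ge1$ put
$$x_M=\min(1,M/\eta)^s,\qquad y_M=\min\big(1,M^{4s-3}\eta^{1-4s}\big).$$
The $\dot H^s$ bound, $V\lesssim\varepsilon$ and (16) give
$$\|P_Mv\|_2\lesssim M^{-s}x_M,\qquad\int_J\|P_Mv\|_4^4\,dt\lesssim M^{d-4s}y_M,\qquad\|P_Mv\|_\infty\lesssim M^\alpha.$$

Let $\lambda=\min(1,\frac{r-2}2)$ and $\mu=\lambda/q'$. We claim that $\mu>\frac14$. If $\lambda=1$, this holds because $q'<2$. Otherwise $\mu=\frac p2-\frac3{2d}$, which exceeds $\frac14$ because $p>1$ and $p>6/d$.

We use the Hölder inequality $\|f\|_r^r\le\|f\|_2^{2-2\lambda}\|f\|_4^{4\lambda}\|f\|_\infty^{r-2-2\lambda}$ with $f=P_Mv$. The powers of $M$ add up to $\alpha r-d=-\sigma q'$. Since $|J|\le1$,
$$\int_J\|P_Mv\|_r^{p+1}dt\le\Big(\int_J\|P_Mv\|_r^r\,dt\Big)^{1/q'}\lesssim M^{-\sigma}x_M^{(2-2\lambda)/q'}y_M^\mu . \tag{17}$$

If $M\le\eta$, then $y_M\le M^{-2}x_M^2$, because $4s-1\ge2s$. The right side of (17) is then at most
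$$M^{-\sigma-2\mu}x_M^{1+3/d}=\varepsilon M^{\frac12-2\mu}(M/\eta)^{3s/d}\le\varepsilon\,\eta^{-c}(M/\eta)^c .$$

If $M\ge\eta$, fix $0<\kappa\le\mu-\frac14$ with $\kappa(4s-3)\le\frac18$. The right side of (17) is then at most
$$M^{-\sigma}\big(\eta^{-2}(M/\eta)^{4s-3}\big)^{\frac14+\kappa}\le\varepsilon\,\eta^{-2\kappa}(\eta/M)^{1/8}.$$

Summing over $M$ in the norm $L^{p+1}_tL^r_x$ gives
$$\int_J\|P_{>2}v\|_r^{p+1}dt\lesssim\varepsilon^{1+c}. \tag{18}$$

**Step 5: the gain for $z$.** On $[t_1-\frac14,t_1]$, (13) gives $\|z\|_q\lesssim\varepsilon$. Only frequencies $1\le M\le4\eta$ occur in $z$, and for these $A_M(z)\lesssim\varepsilon M^{s-3/2}\lesssim\eta^{-1/2}$. By (5),
$$\|P_Mz\|_r^{p+1}\lesssim M^{-\sigma}A_M(z)^\theta\lesssim\varepsilon M^{-1}\eta^{-(\theta-1)/2}.$$
Hence $\|P_{>2}z\|_r^{p+1}\lesssim\varepsilon^{1+c}$ on this interval. Since $P_{>2}u=P_{>2}v+P_{>2}z$, this bound together with (11) and (18) proves (10). ∎

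### 4.3. Starting the induction

**Lemma 9.** *There is $N_1\le\exp(\varepsilon^{-C})T^{-1/2}$ such that every $M\in[N_1/D,N_1]$ is quiet.*

*Proof.* Let $\Lambda=\varepsilon^{-C_2}$, where $C_2=C_2(d,p)$ is large, and let $\delta=(D\Lambda)^{-4s}$. Bernstein's inequality and Young's inequality for sequences give
$$\sum_N\big(N^s\|P_{>N}u(0)\|_2+N^{-\alpha}\|P_{\le N}u(0)\|_\infty\big)^2\le CE^2 .$$
So there is $N_0$ with $T^{-1/2}\le N_0\le\exp(\varepsilon^{-C})T^{-1/2}$ whose summand is at most $\delta^2$. Rescale so that $N_0=1$, and hence $T\ge1$. Put
$$X(t)=\|h(t)\|_2,\qquad Y(t)=\|\ell(t)\|_\infty,\qquad U=(X^2+Y^2)^{1/2}.$$
Then $U(0)\le\delta$ and $U\lesssim1$.

Let $\nu=\sigma/s=1-\frac1{2s}$. Sobolev embedding and interpolation give $\|h\|_r^{p+1}\lesssim X^\nu$. It follows that $\|h\|_{p+1}^{p+1}\le X^2+\|h\|_r^r\lesssim X^\nu$. The mass identity for (6), with Lemmas 3 and 5, gives
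$$|(X^2)'|\lesssim YX^\nu+Y^pX^2+X(X^\nu+Y^p)\lesssim U^{1+\nu}.$$
The equation for $\ell$ and Bernstein's inequality give
$$\|\partial_t\ell\|_\infty\le\|\Delta\ell\|_\infty+\|P_{\le1}F(u)\|_\infty\lesssim Y+Y^{p+1}+\|h\|_r^{p+1}\lesssim U^\nu .$$
Thus $|(U^2)'|\lesssim U^{1+\nu}$ almost everywhere. Integrating the derivative of $(U^2+\delta^2)^{(1-\nu)/2}$, we obtain
$$U(t)\lesssim\delta+|t|^{2s}. \tag{19}$$

For $N\ge2$ we have $P_{>N}u=P_{>N}h$ and $\|P_{\le N}u\|_\rho\lesssim1+N^{s+1/(2p)}X$. Therefore
$$N^\sigma g_N\lesssim(N^sX)^\nu+(N^sX)^p+N^{-1/2}.$$
Now let $\Lambda\le N\le2D\Lambda$ and $-2DN^{-2}\le t\le0$. For large $C_2$ we have $2DN^{-2}\le1\le T$, and (19) gives $N^sX\lesssim D^{2s}\Lambda^{-3s}$. So, again for large $C_2$, we get $N^\sigma g_N\lesssim\varepsilon^2$.

All such $N$ are therefore quiet. Take a dyadic $N_1\in[D\Lambda,2D\Lambda]$ and undo the scaling. ∎

*Proof of Proposition 6.* By Lemmas 8 and 9, every $N\ge N_1$ is quiet. Apply (9) at $t=0$. ∎

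## 5. Proofs of the theorems

**Lemma 10.** *Let $J=[t_0,t_1]$ with $|J|\le\varepsilon N^{-2}$. Suppose that on $J$ we have $\|u\|_{\dot H^s}\le E$ and $A_M(u)\le\varepsilon^{1/2}$ for all $M>N$. Then $S(J)\le1$ and $Z(J)\le2C_1\|u(t_0)\|_{\dot H^s}$.*

*Proof.* Bernstein's inequality gives $\|P_{\le N}u\|_{L^b_{t,x}}\lesssim(|J|N^2)^{1/b}\le\varepsilon^{1/b}$.

For the high frequencies we use Hedberg's pointwise argument. Let $f$ be the spatial maximal function of $|\nabla|^su$. By (5),
$$|P_{>N}u|\lesssim\sum_M\min\big(\varepsilon^{1/2}M^\alpha,\,M^{-s}f\big)\lesssim\varepsilon^{s/d}f^{a/b},$$
where we used $s+\alpha=d/2$ and $2\alpha/d=a/b$. The maximal theorem and (3) give
$$S(J')\lesssim\varepsilon^{1/b}+\varepsilon^{s/d}Z(J')^{a/b}\qquad\text{for }J'=[t_0,t]\subset J.$$
If $Z(J')\le4C_1E$, it follows that $C_1S(J')^p\le\frac12$. Then (3) gives $Z(J')\le2C_1\|u(t_0)\|_{\dot H^s}$. Continuity in $t$ finishes the proof. ∎

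**Proof of Theorem 1.** We may take $I=[T_-,T_+]$. Let $u^\pm(t)=e^{i(t-T_\pm)\Delta}u(T_\pm)$. By the Strichartz estimate, $I$ splits into at most $\varepsilon^{-C}$ intervals $I_j$ on which
$$\big\||\nabla|^su^\pm\big\|_{L^a(I_j\times\mathbb R^d)}\le\varepsilon^4$$
for both signs.

Fix a sign, a time $t\in I_j$ and a frequency $M\ge|I_j|^{-1/2}$. There is $t'\in I_j$ with $|t-t'|\le M^{-2}$ and $\||\nabla|^su^\pm(t')\|_a\le\varepsilon^4M^{2/a}$. Bernstein's inequality gives $A_M(u^\pm(t'))\le C\varepsilon^4$. The kernel of $e^{i(t-t')\Delta}P_{\le2M}$ is uniformly bounded in $L^1$. Hence $A_M(u^\pm(t))\le\varepsilon^3$.

If $t$ lies in the right half of $I_j$, translate $t$ to $0$ and apply Proposition 6 with $T=|I_j|/2$. If $t$ lies in the left half, apply it to the time-reversed solution, using $u^+$ instead of $u^-$. In either case,
$$A_M(u(t))\le\varepsilon^{1/2}\qquad\text{for all }t\in I_j\text{ and }M\ge\exp(\varepsilon^{-C})|I_j|^{-1/2}.$$
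By Lemma 10, $I_j$ is a union of at most $\exp(\varepsilon^{-C})$ intervals on which $S\le1$. Sum over $j$ and recall that $\varepsilon=E^{-C_0}$. ∎

**Proof of Theorem 2.** Let $t\ge T_*/2$. Put $E_0=2+\sup_{[0,t]}\|u\|_{\dot H^s}$ and $E=4C_1E_0$. By Theorem 1 the critical norm is unbounded, so there is a first time $t'\in(t,T_*)$ with $\|u(t')\|_{\dot H^s}=E$.

For all $\tau$ we have $A_M(e^{i\tau\Delta}u(0))\le CM^{s-s'}\|u(0)\|_{\dot H^{s'}}$. So (7) holds with $T=c_u\varepsilon^{6/(s'-s)}$, where $0<c_u\le T_*/2$ is independent of $t$. Proposition 6 then applies at every time in $[t,t']$. It gives $A_M(u)\le\varepsilon^{1/2}$ on $[t,t']$ for all $M>N$, for some $N\le c_u^{-1/2}\exp(E_0^C)$.

If $t'-t\le\varepsilon N^{-2}$, Lemma 10 would give $E\le2C_1E_0$, which is false. Hence
$$T_*-t>\varepsilon N^{-2}\ge c_u\exp(-E_0^C).$$
Taking logarithms proves the theorem. ∎
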